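\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\XX}{\mathscr{X}}
\newcommand{\YY}{\mathscr{Y}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Yh}{\widehat{Y}}

\begin{document}

\title{Sharp Parallel Repetition Bounds\\ for Projection Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how slowly the value of a two-player projection game can decay under parallel repetition. If the game has value $\rho=1-\epsilon$, we prove that $n$ copies have value at most $(2\rho)^{n/2}$ and at most $(1-3\epsilon^2/8)^n$. This improves the bounds $(4\rho)^{n/4}$ and $(1-\epsilon^2/16)^n$ of I.~Dinur and D.~Steurer. We then construct games which show that the exponent $1/2$ and the constants $2$ and $3/8$ are all optimal. The proofs treat the questions as receiver side information, from which both players must identify one common description. The same method gives the exact rate of decay of the odd cycle game.
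\end{abstract}

\section{Introduction}

Suppose that two separated players cannot always win a game. How quickly does their chance of success fall when they must win many copies at once? The answer controls the soundness of two-prover proof systems, and through them many results on the hardness of approximation.

In a {\em game}, a referee sends a question to each player and checks the two answers. The {\em value} is the largest probability with which the players can pass the check. In a {\em projection game}, an answer of the first player leaves at most one acceptable answer for the second; label cover and unique games are of this type. In the {\em parallel repetition}, the players receive $n$ independent pairs of questions and must pass all $n$ checks. Each answer may depend on all of the questions held by that player, so the value of the repetition can be much larger than the $n$th power of the value.

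Raz~\cite{Raz98} proved that the decay is nevertheless exponential, and Holenstein~\cite{Holenstein} simplified the proof. For projection games of value $\rho=1-\epsilon$, Rao~\cite{Rao} obtained the bound $(1-\Omega(\epsilon^2))^n$, which does not depend on the alphabets. The odd cycle game shows that $\epsilon^2$ is the right order~\cite{Raz11,Barak}. Dinur and Steurer~\cite{DS} proved the explicit bounds $(1-\epsilon^2/16)^n$ and $(4\rho)^{n/4}$. Later work includes general games of small value~\cite{BG} and the CHSH game~\cite{Ambainis}. To our knowledge, the bounds of~\cite{DS} are still the best for projection games, and neither the optimal exponent for small $\rho$ nor the optimal constant for small $\epsilon$ has been determined.

We determine both. Let $F(\rho)$ be the largest asymptotic value per copy among projection games of value at most $\rho$. We show that
\begin{align*}
F(\rho)&=\big(1-O(\rho)\big)\sqrt{2\rho} &&\text{as } \rho\to0,\\
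F(1-\epsilon)&=1-\big(\tfrac38+o(1)\big)\epsilon^2 &&\text{as } \epsilon\to0.
\end{align*}
The upper bounds hold for every game and every $n$, without error terms.

Our view of the questions as side information follows the treatment of the Gray--Wyner network with receiver side information by Timo, Grant, Chan and Kramer~\cite{TGCK}. Their converse takes as its auxiliary variable an index produced by the code itself. Their code draws a common description from a random codebook, and two receivers with different side information must both identify it. Two steps of our proof resemble these. An auxiliary variable is first read off a strategy for the repeated game, and it is then used as the common description in a strategy for a single copy.

Section~\ref{Sec:2} states the problem and recalls the result of~\cite{DS}. Section~\ref{Sec:3} introduces common descriptions. Sections~\ref{Sec:4} and~\ref{Sec:5} give an outer and an inner bound on the rate of decay. Section~\ref{Sec:6} shows that the bounds meet for games of small value, for games of value near one, and for the odd cycle game. Section~\ref{Sec:7} concludes.

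\section{The Parallel Repetition Problem}\label{Sec:2}

A projection game $G$ consists of finite question sets $\UU$ and $\VV$, finite answer sets $\XX$ and $\YY$, a probability function $\mu$ on $\UU\times\VV$, and a partial map $\pi_{uv}:\XX\to\YY$ for each pair $(u,v)$. We discard questions of probability zero. The referee draws $(U,V)$ from $\mu$. The $x$-player sees $U$ and answers $X$, and the $y$-player sees $V$ and answers $Y$. They win if $\pi_{UV}(X)$ is defined and equals $Y$. The largest winning probability is $\val(G)$. Shared or private randomness does not increase it.

In the product $G\otimes H$, independent question pairs are drawn for $G$ and $H$, and both games must be won. This is again a projection game. Write $G^n$ for the $n$-fold product. The sequence $\val(G^n)$ is supermultiplicative, so the limit
\begin{equation*}
\val_\infty(G)\triangleq\lim_{n\to\infty}\val(G^n)^{1/n}=\sup_n\val(G^n)^{1/n}
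\end{equation*}
exists. Define
\begin{equation*}
F(\rho)\triangleq\sup\big\{\val_\infty(G):\val(G)\le\rho\big\},
\end{equation*}
where $G$ ranges over all projection games. Thus $F(\rho)$ is the least constant such that $\val(G)\le\rho$ implies $\val(G^n)\le F(\rho)^n$ for all $n$.

\begin{lemma}[{\cite[Thm.~1.1]{DS}}]\label{Lem:DS}
For $0\le\rho\le1$,
\begin{equation*}
F(\rho)\le\left(\frac{2\sqrt\rho}{1+\rho}\right)^{1/2}.
\end{equation*}
\end{lemma}

We quote Lemma~\ref{Lem:DS} only for comparison, but we will use the following quantity from its proof. Given $f:\UU\to\XX$, let $\Yh=\pi_{UV}(f(U))$, which may be undefined. The {\em collision value} $\col(G)\ge0$ is given by
\begin{equation*}
\col(G)^2\triangleq\max_f\ \E\sum_{y\in\YY}\Pr\big[\Yh=y\,\big|\,V\big]^2.
\end{equation*}
The Cauchy--Schwarz inequality shows that $\val(G)\le\col(G)$. The proof in~\cite{DS} constructs a strategy of large collision value and then applies $\col(G)^2\le\val(G)$. We will construct a strategy for $G$ directly, and so avoid this loss.

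\section{Questions as Side Information}\label{Sec:3}

\begin{definition}[Description]
A description for $G$ consists of a finite set $\WW$, a probability function $a_u$ on $\WW$ for each $u\in\UU$, and a probability function $r(\cdot|u,w)$ on $\XX$ for each $(u,w)$.
\end{definition}

A player with side information $u$ selects $w$ according to $a_u$ and answers according to $r(\cdot|u,w)$. For a given description, let
\begin{align}
\notag r_{uv}(y|w)&\triangleq\sum_{x:\,\pi_{uv}(x)=y}r(x|u,w),\\
\label{Eqn:g} g_v(w,y)&\triangleq\E\Big[\sqrt{a_U(w)}\,r_{Uv}(y|w)\,\Big|\,V=v\Big],\\
\notag s_v&\triangleq\sum_{w,y}g_v(w,y)^2.
\end{align}
Note that $\sum_y r_{uv}(y|w)\le1$. Let $\val_+(G)$ be the supremum of $(\E s_V)^{1/2}$ over all descriptions. This is the relaxation of~\cite{DS} in our notation. The supremum does not change if we allow $\sum_w a_u(w)<1$, because the missing mass can be put on a new symbol without decreasing any $s_v$.

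The players must select the same $w$ without communicating. They will do so with the following codebook, which is the exponential race of~\cite{MJ,AS,LA}. Let $T_w$, $w\in\WW$, be independent exponential random variables of mean one, known to both players. For a probability function $a$ on $\WW$, let $W_a$ be the symbol which minimizes $T_w/a(w)$. For two probability functions $a$ and $b$, put
\begin{equation*}
D_{ab}(w)\triangleq\sum_{w'}\max\big\{a(w)b(w'),\,a(w')b(w)\big\}.
\end{equation*}

\begin{lemma}[\cite{MJ,AS}]\label{Lem:race}
If $a(w)b(w)>0$, then
\begin{equation*}
\Pr\big[W_a=W_b=w\big]=\frac{a(w)b(w)}{D_{ab}(w)}\ge\frac{\min\{a(w),b(w)\}}{2}.
\end{equation*}
\end{lemma}

\begin{IEEEproof}
Let $m_{w'}=\max\{a(w')/a(w),\,b(w')/b(w)\}$, so that $m_w=1$. Up to a null set, the event is that $T_{w'}>m_{w'}T_w$ for all $w'\ne w$. Conditioning on $T_w$ shows that its probability is $1/\sum_{w'}m_{w'}$, which is the stated ratio. The inequality holds because $D_{ab}(w)\le a(w)+b(w)$.
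\end{IEEEproof}

\section{An Outer Bound}\label{Sec:4}

Define an increasing function $\Phi:[0,1]\to[0,1]$ by $\Phi(0)=0$, $\Phi(1)=1$ and
\begin{equation}\label{Eqn:Phi}
\Phi\left(\frac{2t^2}{e^{2t}-1-2t}\right)\triangleq\frac{t}{\sinh t},\qquad t>0.
\end{equation}
Both fractions decrease strictly from $1$ to $0$, as the power series of their reciprocals show.

\begin{theorem}[Outer Bound]\label{The:outer}
For all projection games $G_1,\ldots,G_n$,
\begin{equation*}
\val(G_1\otimes\cdots\otimes G_n)\le\prod_{i=1}^n\Phi\big(\val(G_i)\big).
\end{equation*}
Moreover, for $0\le\rho\le1$,
\begin{equation}\label{Eqn:explicit}
F(\rho)\le\Phi(\rho)\le\min\Big\{\sqrt{2\rho},\ 1-\tfrac38(1-\rho)^2\Big\}.
\end{equation}
\end{theorem}

\subsection{Proof: Theorem~\ref{The:outer}}

\subsubsection{The Auxiliary Variable}
We first show that
\begin{equation}\label{Eqn:mult}
\col(G\otimes H)\le\val_+(G)\,\col(H).
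\end{equation}
This step is due to Dinur and Steurer~\cite{DS}, and we include it for completeness.

Mark everything belonging to $H$ with a prime. Let $(X,X')=f(U,U')$ attain $\col(G\otimes H)$, and put $\Yh=\pi_{UV}(X)$ and $\Yh'=\pi'_{U'V'}(X')$. Our auxiliary variable is the pair $(V',\Yh')$. For $w=(v',y')$, let
\begin{multline*}
h(u,x,w)\triangleq\sqrt{\Pr[V'=v']}\\
\times\Pr\big[X=x,\Yh'=y'\,\big|\,U=u,V'=v'\big],
\end{multline*}
and let $h(u,w)=\sum_x h(u,x,w)$. For fixed $u$, the answer $X'$ is a strategy for $H$. Therefore
\begin{equation}\label{Eqn:norm}
\sum_w h(u,w)^2\le\col(H)^2.
\end{equation}
Given $(U,V')$, the pair $(X,\Yh')$ is independent of $V$. Hence $\col(G\otimes H)^2$ equals
\begin{equation}\label{Eqn:col}
\E\sum_{w,y}\Bigg(\E\bigg[\sum_{x:\,\pi_{UV}(x)=y}h(U,x,w)\,\bigg|\,V\bigg]\Bigg)^2.
\end{equation}
If $\col(H)=0$, this vanishes. Otherwise, set $a_u(w)=h(u,w)^2/\col(H)^2$ and $r(x|u,w)=h(u,x,w)/h(u,w)$, with $r$ arbitrary where $h(u,w)=0$. By~\eqref{Eqn:norm}, each $a_u$ has total mass at most one. By~\eqref{Eqn:g}, the expression~\eqref{Eqn:col} equals $\col(H)^2\,\E s_V$. This proves~\eqref{Eqn:mult}.

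Apply~\eqref{Eqn:mult} repeatedly, starting from the game with one question and one answer which is always won. We obtain
\begin{equation}\label{Eqn:prod}
\col(G_1\otimes\cdots\otimes G_n)\le\prod_{i=1}^n\val_+(G_i).
\end{equation}
For the first claim of the theorem, it remains to prove that $\val_+(G)\le\Phi(\val(G))$.

\subsubsection{An Area Inequality}
For probability functions $a$ and $b$ on $\WW$, let
\begin{equation*}
\beta(a,b)\triangleq\sum_w\sqrt{a(w)b(w)},\qquad
\Gamma(a,b)\triangleq\sum_w D_{ab}(w).
\end{equation*}
The first is the Bhattacharyya coefficient. The second is twice the area under the receiver operating characteristic of the pair. Relations between these quantities are studied in detection theory~\cite{Shapiro}; we need the following form.

\begin{lemma}\label{Lem:area}
For all $a$, $b$ and $t>0$,
\begin{equation*}
\Gamma(a,b)+\frac{2\beta(a,b)}{\sinh t}\le1+\coth t+\frac{t}{\sinh^2t}.
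\end{equation*}
\end{lemma}

\begin{IEEEproof}
Discard the symbols with $a(w)=b(w)=0$, and order the others so that $b(w)/a(w)\in[0,\infty]$ is non-decreasing. Let $(A(\tau),B(\tau))$ be the polygonal path from $(0,0)$ to $(1,1)$ whose successive increments are $(a(w),b(w))$. If $w$ precedes $w'$, then $a(w)b(w')\ge a(w')b(w)$. Consequently,
\begin{equation*}
\Gamma(a,b)=\int 2A\dot B\,d\tau,\qquad\beta(a,b)=\int\sqrt{\dot A\dot B}\,d\tau.
\end{equation*}
Put $c=\coth t-1>0$. By the inequality of arithmetic and geometric means,
\begin{equation*}
\frac{2\sqrt{\dot A\dot B}}{\sinh t}\le(2B+c)\dot A+\frac{\dot B}{(2B+c)\sinh^2t}.
\end{equation*}
Add $2A\dot B$ to both sides. The right side becomes the derivative of
\begin{equation*}
2AB+cA+\frac{\ln(2B+c)}{2\sinh^2t}.
\end{equation*}
Integrating, and using $(2+c)/c=e^{2t}$, completes the proof.
\end{IEEEproof}

\subsubsection{A Strategy for One Copy}
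Fix a description. For each $v$ with $s_v>0$, define probability functions $b_v$ on $\WW$ and $q(\cdot|v,w)$ on $\YY$ by
\begin{equation*}
b_v(w)\,q(y|v,w)=g_v(w,y)^2/s_v.
\end{equation*}
The players share the codebook of Section~\ref{Sec:3}. The $x$-player selects $w=W_{a_U}$ and draws an answer from $r(\cdot|U,w)$. The $y$-player selects $w=W_{b_V}$ and draws an answer from $q(\cdot|V,w)$, or answers arbitrarily if $s_V=0$.

Fix $v$ with $s_v>0$, and write $\E_v$ for expectation given $V=v$. We abbreviate $a_U(w)$, $b_v(w)$, $r_{Uv}(y|w)$, $q(y|v,w)$ and $D_{a_Ub_v}(w)$ to $a$, $b$, $r$, $q$ and $D$. Sums are over the pairs $(w,y)$ with $ab>0$. By Lemma~\ref{Lem:race}, the conditional winning probability $P_v$ satisfies
\begin{equation}\label{Eqn:win}
P_v\ge\E_v\sum\frac{ab}{D}\,rq.
\end{equation}
Since $\sqrt{bq}=g_v(w,y)/\sqrt{s_v}$, equation~\eqref{Eqn:g} gives
\begin{equation}\label{Eqn:aff}
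\E_v\sum r\sqrt{abq}=\sqrt{s_v}.
\end{equation}
We use~\eqref{Eqn:aff} twice. First, the Cauchy--Schwarz inequality,~\eqref{Eqn:win} and $\sum_y r\le1$ yield
\begin{align}
\notag s_v&\le\Big(\E_v\sum\frac{ab}{D}\,rq\Big)\Big(\E_v\sum Dr\Big)\\
\label{Eqn:CS}&\le P_v\cdot\E_v\Gamma(a_U,b_v).
\end{align}
Second, $\sum_y r\sqrt q\le1$ yields
\begin{equation}\label{Eqn:beta}
\sqrt{s_v}\le\E_v\beta(a_U,b_v)\le1.
\end{equation}

For $0<s<1$, let $t>0$ solve $\sqrt s=t/\sinh t$, and put
\begin{equation*}
\gamma(s)\triangleq1+\coth t-\frac{t}{\sinh^2t}.
\end{equation*}
This function extends continuously to $[0,1]$, with $\gamma(0)=2$ and $\gamma(1)=1$. Apply Lemma~\ref{Lem:area} with the $t$ belonging to $s_v$, or let $t\to0$ if $s_v=1$. Together with~\eqref{Eqn:beta}, this gives $\E_v\Gamma(a_U,b_v)\le\gamma(s_v)$. Hence, by~\eqref{Eqn:CS},
\begin{equation*}
P_v\ge\Psi(s_v),\qquad\text{where }\Psi(s)\triangleq s/\gamma(s).
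\end{equation*}
This inequality also holds when $s_v=0$.

To average over $v$, observe that
\begin{equation*}
\frac{d\gamma}{dt}=\frac{2(t\cosh t-\sinh t)}{\sinh^3t}=-\frac1t\,\frac{ds}{dt}.
\end{equation*}
Thus $\gamma'(s)=-1/t$. Since $t$ decreases with $s$, the function $\gamma$ is decreasing and concave. It follows that $1/\gamma$, and therefore $\Psi$, is increasing and convex. By Jensen's inequality, $\val(G)\ge\Psi(\E s_V)$. Taking the supremum over descriptions gives $\val(G)\ge\Psi(\val_+(G)^2)$. Finally,
\begin{equation*}
\Psi\left(\frac{t^2}{\sinh^2t}\right)=\frac{t^2}{e^t\sinh t-t}=\frac{2t^2}{e^{2t}-1-2t}.
\end{equation*}
So $\Phi$ is the inverse of $z\mapsto\Psi(z^2)$, and $\val_+(G)\le\Phi(\val(G))$ as required.

\subsubsection{The Explicit Bounds}
Since $\gamma\le2$, we have $\rho=\Psi(\Phi(\rho)^2)\ge\Phi(\rho)^2/2$. This is the first bound in~\eqref{Eqn:explicit}.

The second is clear for $\rho\in\{0,1\}$. Otherwise, let $\rho=1-\epsilon$ correspond to $t$ in~\eqref{Eqn:Phi}. From $\sinh t\ge t+t^3/6$ we get
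\begin{equation*}
1-\Phi(\rho)\ge t^2/(6+t^2).
\end{equation*}
If $t\ge2$, the right side is at least $2/5>3/8$. Suppose $t<2$. We have $1/\rho=\sum_{j\ge0}c_jt^j$, where $c_0=1$, $c_1=2/3$ and $c_{j+1}/c_j=2/(j+3)\le1/2$ for $j\ge1$. Hence
\begin{equation*}
\frac1\rho\le1+\frac{2t/3}{1-t/2}=\frac{6+t}{6-3t},
\end{equation*}
that is, $\epsilon\le4t/(6+t)$. Therefore
\begin{equation*}
\frac38\epsilon^2\le\frac{6t^2}{(6+t)^2}\le\frac{t^2}{6+t^2},
\end{equation*}
where the last step holds for $t\le12/5$. \hfill$\blacksquare$

\section{An Inner Bound}\label{Sec:5}

Call $G$ {\em symmetric} if $\UU=\VV$, $\XX=\YY$, $\mu(u,v)=\mu(v,u)$, and $\pi_{uv}(x)=y$ exactly when $\pi_{vu}(y)=x$. Consider a description whose answer is a function $x(u,w)$. Let $J(u,v,w)$ be one if the answers $x(u,w)$ and $x(v,w)$ win on the questions $(u,v)$, and zero otherwise. Put
\begin{equation*}
B\triangleq\E\sum_w\sqrt{a_U(w)a_V(w)}\,J(U,V,w).
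\end{equation*}

\begin{theorem}[Inner Bound]\label{The:inner}
If $G$ is symmetric, then $\val_\infty(G)\ge B$ for every such description.
\end{theorem}

\begin{remark}
The strategy behind Theorem~\ref{The:inner} is that of Raz~\cite{Raz11} and Barak {\em et al.}~\cite{Barak}. We give the proof because we need its exact exponent.
\end{remark}

\begin{remark}
The games in Section~\ref{Sec:6} use partial maps, but this is not essential. Add an independent uniform tag $\tau\in\{1,\ldots,M\}$ to the $x$-player's question, and map every rejected answer to a new symbol $\bot_\tau\in\YY$. The maps become total, the value grows by at most $1/M$, and $\val_\infty$ does not decrease.
\end{remark}

\subsection{Proof: Theorem~\ref{The:inner}}

\subsubsection{Strategy}
The players share the codebook of Section~\ref{Sec:3} on $\WW^n$. A player with questions $u^n$ uses the probability function $\prod_i a_{u_i}(w_i)$ to select a word $w^n$, and answers $x(u_i,w_i)$ in copy $i$.

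\subsubsection{Winning Probability}
We may assume that $B>0$. Give $(u,v,w)$ the probability function
\begin{equation*}
\mu(u,v)\sqrt{a_u(w)a_v(w)}\,J(u,v,w)/B,
\end{equation*}
and let $\Lambda=\ln(a_u(w)/a_v(w))$. This random variable is bounded, and its mean is zero by symmetry. Let $\sigma^2$ be its variance, and let $\Lambda_1,\ldots,\Lambda_n$ be independent copies. Lemma~\ref{Lem:race} and the identity $\min\{a,b\}=\sqrt{ab}\,e^{-|\ln(a/b)|/2}$ give
\begin{equation*}
\val(G^n)\ge\frac{B^n}{2}\,\E e^{-|\Lambda_1+\cdots+\Lambda_n|/2}\ge\frac{B^n}{2}\,e^{-\sigma\sqrt n/2}.
\end{equation*}
The last step uses Jensen's inequality and $\E|\sum_i\Lambda_i|\le\sigma\sqrt n$. Now take $n$th roots. \hfill$\blacksquare$

\section{Three Families of Games}\label{Sec:6}

The first two families are agreement games, in which both players must name the same permitted index. Games of this kind were used in~\cite{Bavarian} to prove limits on correlated sampling.

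\subsection{Games of Small Value}

\begin{theorem}\label{The:small}
For $0<\rho<1$,
\begin{equation*}
\sqrt{\rho(2-\rho)}\le F(\rho)\le\sqrt{2\rho}.
\end{equation*}
\end{theorem}

\begin{IEEEproof}
The upper bound is in Theorem~\ref{The:outer}. For the lower bound, put $\kappa=2/\rho-1>1$ and fix $L\ge3$. Consider the Markov chain on $\{0,\ldots,L\}$ which steps up with probability $1/(\kappa+1)$ and down with probability $\kappa/(\kappa+1)$. A step that would leave the range is replaced by staying in place. The chain is reversible, with stationary law $c\kappa^{-l}$ for a constant $c$.

Let $(U_i,V_i)$, $i=1,\ldots,k$, be independent copies of one step of the stationary chain. The questions are $U=(U_1,\ldots,U_k)$ and $V=(V_1,\ldots,V_k)$. The players win if they name the same index $i$ and both $U_i$ and $V_i$ lie in $\{1,\ldots,L-1\}$. This is a symmetric projection game.

Let $I$ and $I'$ be the indices named in some deterministic strategy. The chain never stays at an interior state, so a win implies $V_I=U_I+1$ or $U_{I'}=V_{I'}+1$. Since $I$ is a function of $U$, the first event has probability at most $1/(\kappa+1)$. By reversibility, so does the second. The value is therefore at most $2/(\kappa+1)=\rho$.

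Let $\phi(l)=\kappa^l$ for $1\le l\le L-1$, and $\phi(0)=\phi(L)=0$. Take $\WW=\{1,\ldots,k\}$ and $x(u,w)=w$. Let $a_u(i)$ be proportional to $\phi(u_i)$, or arbitrary if all of these numbers vanish. By the law of large numbers and bounded convergence, as $k\to\infty$,
\begin{equation*}
B\to\frac{\E\sqrt{\phi(U_1)\phi(V_1)}}{\E\phi(U_1)}=\frac{L-2}{L-1}\cdot\frac{2\sqrt\kappa}{\kappa+1}.
\end{equation*}
Apply Theorem~\ref{The:inner} and let $L\to\infty$. Finally, $2\sqrt\kappa/(\kappa+1)=\sqrt{\rho(2-\rho)}$.
\end{IEEEproof}

\begin{remark}
For $\rho=2/d$, the lower bound is Kesten's spectral radius $2\sqrt{d-1}/d$ of the $d$-regular tree~\cite{Kesten}. The chain above is modeled on the levels of that tree.
\end{remark}

\subsection{Games of Value Near One}

Theorem~\ref{The:small} gives only $F(1-\epsilon)\ge\sqrt{1-\epsilon^2}$, which has the constant $1/2$. To reach $3/8$, we replace the steps $\pm1$ by uniformly distributed steps.

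\begin{theorem}\label{The:large}
As $\epsilon\to0$,
\begin{equation*}
F(1-\epsilon)=1-\big(\tfrac38+o(1)\big)\epsilon^2.
\end{equation*}
\end{theorem}

The upper bound is again in Theorem~\ref{The:outer}. For the lower bound, we analyze a game with continuous questions and then make it finite.

\subsubsection{The Game}
Fix $L>0$ and $k\ge4$. Let $\mathbb{T}=\mathbb{R}/(L+1)\mathbb{Z}$, and let $p$ be a smooth positive probability density on $\mathbb{T}$ with $p'=-p$ on $[0,L]$. Let $\zeta$ be a fixed smooth, non-negative and non-zero function with compact support in $(0,1)$. Define $\psi(z)=Ce^{z/2}\zeta(z/L)$ on $[0,L]$ and $\psi=0$ elsewhere, where $C>0$ is chosen so that $\int\psi^2p=1$. Since $\int\zeta\zeta'=0$,
\begin{equation}\label{Eqn:psi}
\int(\psi')^2p=\frac14+\frac{\int(\zeta')^2}{L^2\int\zeta^2}.
\end{equation}

For $z\in\mathbb{T}^k$, put $P(z)=\prod_i p(z_i)$ and $S(z)=k^{-1}\sum_i\psi(z_i)^2$. We also write $P$ for the measure with this density. The open sets
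\begin{equation*}
O_0=\{S<1/2\},\qquad O_i=\{z:z_i\in(0,L)\},\ \ 1\le i\le k,
\end{equation*}
cover $\mathbb{T}^k$. By Hoeffding's inequality, $P(O_0)$ tends to zero exponentially in $k$.

Let $Z$ have law $P$, and let $\xi$ be independent of $Z$ and uniform on $[-1,1]^k$. In the game $G_\delta$, the questions are
\begin{equation*}
U=Z-\delta\xi,\qquad V=Z+\delta\xi.
\end{equation*}
The players use measurable strategies. They win if they name the same $i\in\{0,\ldots,k\}$ and both $U$ and $V$ lie in $O_i$.

\subsubsection{The Value of One Copy}
We use the following standard facts on sets of finite perimeter~\cite[Ch.~3 and Thm.~4.17]{AFP}. If $\|\one_\Omega(\cdot+h)-\one_\Omega\|_1=O(|h|)$, then $\Omega$ has finite perimeter. In that case, the distributional gradient of $\one_\Omega$ is $-\nu\,d\mathcal{H}^{k-1}$ on the reduced boundary $\partial^*\Omega$, where $\nu$ is the outer unit normal. In a finite partition into such sets, $\mathcal{H}^{k-1}$-almost every point of one reduced boundary lies in exactly one other, and the two normals there are opposite. The proof below combines a compactness argument as in~\cite{BBM} with a paired calibration in the sense of~\cite{LM}.

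\begin{lemma}\label{Lem:cal}
For fixed $L$ and $k$,
\begin{equation*}
\liminf_{\delta\to0}\frac{1-\val(G_\delta)}{\delta}\ge\frac23\big(1-P(O_0)\big).
\end{equation*}
\end{lemma}

\begin{IEEEproof}
Take a sequence $\delta\to0$ and strategies $(f_1,f_2)$ whose losing probabilities $\ell$ satisfy $\ell/\delta\to\lambda<\infty$. It suffices to bound $\lambda$ from below. Implied constants may depend on $L$, $k$ and $\lambda$. We may assume that each player names $i$ only on $O_i$, so that
\begin{equation*}
\ell=\Pr\big[f_1(Z-\delta\xi)\ne f_2(Z+\delta\xi)\big].
\end{equation*}
A shift by $\delta\xi$ changes $P$ by a factor $1+O(\delta)$, and $\xi$ has the same law as $-\xi$. Hence each of $f_1(Z\pm2\delta\xi)$ differs from $f_2(Z)$ with probability at most $(1+O(\delta))\ell$. Writing $A_i=f_1^{-1}(i)$, we get
\begin{multline}\label{Eqn:nonlocal}
\sum_{i=0}^k\E\int\big|\one_{A_i}(z+2\delta\xi)-\one_{A_i}(z-2\delta\xi)\big|P(z)\,dz\\
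\le4\big(1+O(\delta)\big)\ell.
\end{multline}

The function $m_i(h)=\|\one_{A_i}(\cdot+h)-\one_{A_i}\|_1$ is even and subadditive. Since $P$ is bounded below,~\eqref{Eqn:nonlocal} shows that its average over $[-4\delta,4\delta]^k$ is $O(\delta)$. For $h\in[-2\delta,2\delta]^k$, average the inequality $m_i(h)\le m_i(h')+m_i(h+h')$ over $h'\in[-2\delta,2\delta]^k$. This gives $m_i(h)=O(\delta)$. By subadditivity, $m_i(h)=O(|h|+\delta)$ for all $h$.

By the Kolmogorov--Riesz theorem, we may pass to a subsequence on which $\one_{A_i}\to\one_{\Omega_i}$ in $L^1$ for every $i$. Up to null sets, the $\Omega_i$ partition $\mathbb{T}^k$ and satisfy $\Omega_i\subseteq O_i$. The bound on $m_i$ shows that they have finite perimeter. Let $\nu^i$ be the outer normal of $\Omega_i$, and let $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$.

For fixed $\xi$, the difference in~\eqref{Eqn:nonlocal}, divided by $4\delta$, converges as a distribution to the derivative of $\one_{\Omega_i}$ along $\xi$. Lower semicontinuity of total variation and Fatou's lemma therefore give
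\begin{align}
\notag\lambda&\ge\sum_{i=0}^k\int_{\partial^*\Omega_i}\E\big|\langle\nu^i,\xi\rangle\big|\,P\,d\mathcal{H}^{k-1}\\
\label{Eqn:interfaces}&=2\sum_{i<j}\int_{\Sigma_{ij}}\E\big|\langle\nu^i,\xi\rangle\big|\,P\,d\mathcal{H}^{k-1}.
\end{align}

Let $\xi_0$ be a further independent uniform variable on $[-1,1]$, and set the zeroth component of every normal to zero. For $i\ne j$, we have $\E[\mathrm{sgn}(\xi_j-\xi_i)\,|\,\xi_j]=\xi_j$ and $\E\xi_j^2=1/3$. Thus, on $\Sigma_{ij}$,
\begin{align*}
\E\big|\langle\nu^i,\xi\rangle\big|&\ge\E\big[\langle\nu^i,\xi\rangle\,\mathrm{sgn}(\xi_j-\xi_i)\big]\\
&=\tfrac13\big(\nu^i_j-\nu^i_i\big)=-\tfrac13\big(\nu^j_j+\nu^i_i\big).
\end{align*}
Insert this in~\eqref{Eqn:interfaces}, regroup the terms by cell, and apply the divergence theorem:
\begin{equation*}
\lambda\ge-\frac23\sum_{i=1}^k\int_{\partial^*\Omega_i}\nu^i_iP\,d\mathcal{H}^{k-1}=-\frac23\sum_{i=1}^k\int_{\Omega_i}\partial_iP\,dz.
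\end{equation*}
For $i\ge1$, we have $\partial_iP=-P$ on $O_i\supseteq\Omega_i$. The right side is therefore $\frac23(1-P(\Omega_0))\ge\frac23(1-P(O_0))$.
\end{IEEEproof}

\subsubsection{A Description}
Let $\chi\ge0$ be smooth, equal to one on $[0,1/4]$ and to zero on $[1/3,\infty)$. Put
\begin{equation*}
\Theta(z)=\big(\chi(S(z)),\psi(z_1),\ldots,\psi(z_k)\big),\qquad\theta=\Theta/|\Theta|.
\end{equation*}
Since $|\Theta|^2=\chi(S)^2+kS\ge1$, the unit vector $\theta$ is smooth. Its component $\theta_i$ has compact support in $O_i$. Take $\WW=\{0,\ldots,k\}$, $a_u(i)=\theta_i(u)^2$ and $x(u,w)=w$. By Taylor's theorem,
\begin{align}
\notag B&=\E\langle\theta(U),\theta(V)\rangle=1-\tfrac12\E|\theta(U)-\theta(V)|^2\\
\label{Eqn:B}&=1-\tfrac23K\delta^2+O(\delta^3),
\end{align}
where $K=\E\sum_j|\partial_j\theta(Z)|^2$.

We have $|\partial_j\theta|\le|\partial_j\Theta|/|\Theta|$. On $O_0$, the sum defining $K$ is $O(k)$, so this set contributes $o(1)$ as $k\to\infty$. Outside $O_0$, the sum is at most $k^{-1}\sum_j\psi'(Z_j)^2/S(Z)$. This ratio is bounded there, uniformly in $k$, and it converges in probability to~\eqref{Eqn:psi}.

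Given $0<\eta<1$, we can therefore choose $L$ and then $k$ so that $K\le(1+\eta)/4$ and $P(O_0)<\eta$. By Lemma~\ref{Lem:cal} and~\eqref{Eqn:B}, all sufficiently small $\delta$ satisfy
\begin{equation}\label{Eqn:both}
\val(G_\delta)\le1-\tfrac23(1-\eta)\delta,\qquad B>1-\tfrac16(1+2\eta)\delta^2.
\end{equation}

\subsubsection{A Finite Game}
Fix such a $\delta$, and divide $\mathbb{T}^k$ into small cubes. Tell each player only the cube which contains the question, and permit the answer $i$ only on cubes contained in $O_i$. The result is a finite symmetric projection game. Each of its strategies is also a strategy for $G_\delta$ and wins there at least as often, so the first bound in~\eqref{Eqn:both} still holds.

On each cube, use the probability function $a_z$ of its center $z$. Once the cubes are small enough, it is supported on permitted answers, because $\theta_i$ has compact support in $O_i$. By uniform continuity, the second bound in~\eqref{Eqn:both} also holds for small enough cubes. Theorem~\ref{The:inner}, with $\epsilon=\frac23(1-\eta)\delta$, now gives
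\begin{equation*}
F(1-\epsilon)\ge1-\frac38\cdot\frac{1+2\eta}{(1-\eta)^2}\,\epsilon^2
\end{equation*}
for all sufficiently small $\epsilon$. Since $\eta$ is arbitrary, Theorem~\ref{The:large} follows. \hfill$\blacksquare$

\subsection{The Odd Cycle Game}

Let $m\ge3$ be odd. We consider the symmetric form $C_m$ of the odd cycle game~\cite{FKO,Raz11}. The question $U$ is uniform on $\mathbb{Z}_m$, and $V$ equals $U$, $U+1$ or $U-1$ with probabilities $1/2$, $1/4$ and $1/4$. The answers are bits. They must be equal if $U=V$ and different otherwise. The following result needs only~\eqref{Eqn:prod}, Theorem~\ref{The:inner} and the sine profile used in~\cite{AK}.

\begin{theorem}\label{The:cycle}
$\displaystyle\val_\infty(C_m)=\cos^2\frac{\pi}{2m+2}$.
\end{theorem}

\begin{IEEEproof}
Let $G$ be the following projection game. The $y$-player receives a uniform edge of the cycle and answers with one of its two proper colorings. The $x$-player receives a uniform endpoint of that edge and answers with a color, which must agree with the coloring.

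Two endpoints drawn independently from one uniform edge are distributed as the questions of $C_m$. Their colors win $C_m$ exactly when they determine the same coloring of the edge. By the Cauchy--Schwarz inequality and~\eqref{Eqn:prod},
\begin{equation*}
\val(C_m^n)\le\col(G^n)^2\le\val_+(G)^{2n}.
\end{equation*}

Fix a description for $G$. Since $\E s_V$ is convex in $r$, we may assume that the answers are deterministic. Fix $w$ and put $z_u=\sqrt{a_u(w)}$. For the edge $v=\{u,u+1\}$, the sum $\sum_y g_v(w,y)^2$ is $(z_u+z_{u+1})^2/4$ if the two colors differ, and $(z_u^2+z_{u+1}^2)/4$ otherwise. At least one edge is of the second kind, because $m$ is odd. The path on $m$ vertices has largest eigenvalue $2\cos(\pi/(m+1))$, so
\begin{equation*}
\sum_{v,y}g_v(w,y)^2\le\frac12\Big(1+\cos\frac{\pi}{m+1}\Big)\sum_u a_u(w).
\end{equation*}
Summing over $w$ and dividing by $m$ gives $\val_+(G)^2\le\cos^2(\pi/(2m+2))$.

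For the lower bound, take $\WW=\mathbb{Z}_m$. Let $j\in\{1,\ldots,m\}$ be congruent to $u-w$ modulo $m$, and set
\begin{equation*}
a_u(w)=\frac{2}{m+1}\sin^2\frac{\pi j}{m+1},\qquad x(u,w)=j\bmod2.
\end{equation*}
The square roots of these probabilities form the leading unit eigenvector of the path. Hence $B=\frac12+\frac12\cos(\pi/(m+1))$, and Theorem~\ref{The:inner} completes the proof.
\end{IEEEproof}

\section{Conclusion}\label{Sec:7}

We bounded the value of repeated projection games by turning a strategy for many copies into a common description for one copy. The resulting bound has the optimal exponent and constant for games of small value, and the optimal constant for games of value near one. We have not determined $F$ exactly between these two regimes. For example, our results give $0.866<F(1/2)<0.878$, where Lemma~\ref{Lem:DS} gives $F(1/2)\le0.971$.

\end{document}
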